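\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\agr}[1]{\mathcal{G}(#1)}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Rh}{\widehat{R}}

\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Normal transversality and generators of prime ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A$ be a noetherian commutative ring and $I$ an ideal of $A$. We write
$\mu(I)$ for the least number of generators of $I$ and
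$\agr{I}=\oplus_{n\geq 0}I^{n}/I^{n+1}$ for its {\em associated graded ring}.
The ring $A$ is {\em normally flat along} $I$ if $\agr{I}$ is flat over $A/I$.
It is {\em $J$-$2$} if every finitely generated $A$-algebra has open regular
locus; excellent rings have this property. A prime ideal is a {\em complete
intersection} if it is generated by a regular sequence. Length is denoted by
$\ell$, and the multiplicity of a local ring $R$ by $e(R)$.

The ideals of a noetherian local ring $R$ have a bounded number of generators
exactly when $\dim R\leq 1$. In 1978 Sally showed that the ideals $I$ with
${\rm depth}\,R/I>0$ have a bounded number of generators exactly when
$\dim R\leq 2$ (see Chapter 3 of \cite{sally}). She asked whether a bound for
the {\em prime} ideals alone already forces $\dim R\leq 2$. In 2007 Shimoda asked
whether this conclusion holds at least when all the non-maximal primes are
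complete intersections (see \cite{gop1}). Our main result answers both
questions, with no hypothesis on the ring.

\begin{itheorem}\label{imain}
Let $A$ be a noetherian ring and let $h$ be an integer with $2\leq h<\dim A$.
Then, for every integer $m$, there is a prime ideal $P$ of $A$ of height $h$
with $\mu(P)\geq m$.
\end{itheorem}

Primes with arbitrarily many generators were found by Macaulay in polynomial
rings (see \cite{abhyankar}) and by Moh \cite{moh} in the ring of power series
in three variables over a field of characteristic zero. The closest work on
general local rings that we know is that of Goto, O'Carroll and
Planas-Vilanova. They reduced Shimoda's question to dimension three and settled
it for regular local rings and for standard graded algebras \cite{gop1}. They
also found primes of height two with three generators in Gorenstein Nagata local
rings of dimension three and multiplicity at most three \cite{gop2}. From them we
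take the device of substituting a system of parameters into the equations of a
space curve. Its difficulty is that the resulting ideal may split, and its
components may need very few generators.

Theorem \ref{imain} follows from a local statement which also controls the
multiplicity. For $h=2$ the order of growth cannot be improved
(Example \ref{sharp}).

\begin{itheorem}\label{ilocal}
Let $R$ be a noetherian local domain of dimension $h+1\geq 3$. There is a
constant $C$ such that, for infinitely many integers $a\geq 1$, the ring $R$ has
a prime ideal $P$ of height $h$ with
\[
\mu(P)\geq \binom{a+h-1}{h-1}\qquad\mbox{and}\qquad
e(R/P)\leq C\binom{a+h-1}{h}.
\]
\end{itheorem}

Our construction resembles the normal transversality of Planas-Vilanova \cite{pv},
which extends work of Hironaka and Grothendieck. If a local ring is normally flat
along a regular centre $J$, and $I$ is generated by lifts of parameters of that
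centre, then $\agr{I+J}\simeq\agr{I}\otimes\agr{J}$. By generic flatness, this
allows one to study special points from the generic point of $J$, uniformly.

We take for $J$ a curve $\fp$ in a component $T$ of the completion of $R$, with
$T_{\fp}$ regular, and for $I$ a high power $(t^{w})$ of a parameter along the
curve. Normal flatness holds at the generic point of the curve and may fail at
the closed point. However, the errors this causes are killed by an element
outside $\fp$ which does not depend on $w$, and this is enough to treat
$\agr{I+J}$ as a polynomial ring. We then choose a branch whose conjugates are in
general position for the forms of degree less than $a$. As $w$ grows, the
corresponding primes of $R$ approach $\fp^{a}$ at the generic point of the curve,
so they need as many generators as $\fp^{a}T_{\fp}$ does. The last step is the
usual Artin--Rees argument for adic approximations, as in \cite{eisenbud}.

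The results of \cite{pv} are needed only for the converse, which gives
a global form of the answer.

\begin{itheorem}\label{iglobal}
Let $A$ be a $J$-$2$ ring, for instance an excellent ring. The following two
conditions are equivalent:
\begin{itemize}
\item[$(i)$] There is an integer $s$ such that $\mu(P)\leq s$ for all prime
ideals $P$ of $A$.
\item[$(ii)$] $\dim A\leq 2$.
\end{itemize}
\end{itheorem}

For local rings we obtain the statements asked for by Sally and Shimoda.

\begin{icorollary}\label{isally}
The prime ideals of a noetherian local ring $R$ have a bounded number of
generators if and only if $\dim R\leq 2$. In particular, if every non-maximal
prime of $R$ is a complete intersection, then $\dim R\leq 2$.
\end{icorollary}

\section{Normal transversality along a curve}\label{curve}

In this section $(R,\fm)$ is a noetherian local domain of dimension $h+1\geq 3$.
Fix a minimal prime $\fp_{0}$ of the completion $\Rh$ with
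$\dim\Rh/\fp_{0}=h+1$. Put $T=\Rh/\fp_{0}$ and let $\fn$ be its maximal ideal.
By flatness $\fp_{0}\cap R=0$, so we regard $R$ as a subring of $T$. If $R$
contains a field, let $t$ be any nonzero element of $\fm$. Otherwise let $t$ be
the characteristic of $R/\fm$, which is again a nonzero element of $\fm$.

\begin{lemma}\label{param}
There are a prime $\fp$ of $T$ and elements $y=y_{1},\ldots,y_{h}$ of $\Rh$ such
that:
\begin{itemize}
\item[$(a)$] $t,y$ is a system of parameters of $\Rh$.
\item[$(b)$] $\dim T/\fp=1$, $t\notin\fp$, and $T_{\fp}$ is regular of dimension
$h$ with maximal ideal $(y)T_{\fp}$.
\end{itemize}
\end{lemma}

\pf The complete local domain $T$ is excellent, so there is a nonzero $f\in T$
with $T_{f}$ regular. Extend $tf$ to a system of parameters
$tf,f_{1},\ldots,f_{h}$ of $T$ and let $\fp$ be a minimal prime of
$(f_{1},\ldots,f_{h})$. Then $\dim T/\fp=1$ and $tf\notin\fp$. Hence $T_{\fp}$ is
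regular, and its dimension is $h$ because $T$ is catenary.

Let $\mathfrak{P}$ be the preimage of $\fp$ in $\Rh$. We have
$\dim\Rh/t\Rh=h$. Suppose $y_{1},\ldots,y_{i-1}\in\mathfrak{P}$ have been chosen,
where $i\leq h$, and that $\Rh/(t,y_{1},\ldots,y_{i-1})$ has dimension $h+1-i$.
No prime of this dimension containing $(t,y_{1},\ldots,y_{i-1})$ can contain
$\mathfrak{P}$: it would be equal to $\mathfrak{P}$, and $t\notin\mathfrak{P}$.
Nor is $\mathfrak{P}$ contained in the preimage of
$(y_{1},\ldots,y_{i-1})T_{\fp}+\fp^{2}T_{\fp}$. By prime avoidance, which allows
one of the ideals not to be prime, there is $y_{i}\in\mathfrak{P}$ outside all
these ideals. The resulting sequence satisfies $(a)$ and $(b)$. \fin

We now fix the objects attached to this curve. If $R$ contains a field, let
$\Lambda=k[[t]]\subset T$, where $k$ is a coefficient field of $T$. Otherwise let
$\Lambda$ be a coefficient ring of $T$. In both cases $\Lambda$ is a complete
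discrete valuation ring with uniformizer $t$. It contains the subring
$\Lambda_{0}$ of $R$ generated by $t$, which is infinite. If $t,x$ is any system
of parameters of $T$, then the subring $\Lambda[[x]]$ of $T$ is a power series
ring, and $T$ is generated as a module over it by $\ell(T/(t,x)T)$ elements (see
\S 29 of \cite{matsumura}).

Let $K$ be the fraction field of $\Lambda$, $\Omega$ an algebraic closure of $K$,
and $v$ the unique valuation of $\Omega$ extending that of $K$, with $v(t)=1$.
The ring $O=T/\fp$ is a finite free $\Lambda$-module. Embed it in $\Omega$ over
$\Lambda$ and let
\[
\psi:T\longrightarrow O\subset\Omega
\]
be the resulting map. Let $K'$ be the fraction field of $O$, put $n=[K':K]$, and
let $\frac{1}{q}\mathbb{Z}$ be the value group of $K'$. The valuation ring of $K'$
is finite over $\Lambda$, so there is an integer $c_{0}$ such that
\begin{equation}\label{conductor}
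\mbox{every element of $O$ of value at least $c_{0}$ lies in $tO$.}
\end{equation}
By Lemma \ref{param} $(b)$, there is $g\in T\setminus\fp$ with
$g\fp\subset(y)T$. Put $C=\ell(\Rh/(t,y))$ and fix an integer
$c>C\,v(\psi(g))$.

The elements $y_{i}$ need not lie in $R$, so we approximate them. For each
integer $w\geq c$, choose $x=x_{1},\ldots,x_{h}$ in $R$ with
\begin{equation}\label{approx}
x_{i}-y_{i}\in\fm^{w}\Rh\cap\fm(t^{w},y)\Rh .
\end{equation}
This is possible because the right-hand side contains a power of $\fm\Rh$. By
Nakayama's lemma $(t^{w},x)\Rh=(t^{w},y)\Rh$, and hence $(t,x)\Rh=(t,y)\Rh$. Put
\[
\fa=(t^{w},x)T=(t^{w},y)T.
\]
The sequence $x$ and the ideal $\fa$ depend on $w$. The objects fixed before
them do not.

The next lemma moves the curve in a prescribed normal direction, while keeping it
close to the branch $\fp$ of $V(y)$.

\begin{lemma}\label{move}
Let $\eta_{1},\ldots,\eta_{h}\in\Omega$ be integral over $\Lambda$ and let
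$w\geq c$. There is a homomorphism of $\Lambda$-algebras
$\varphi:T\rightarrow\Omega$ such that:
\begin{itemize}
\item[$(a)$] $\varphi(T)$ is integral over $\Lambda$, and
$\varphi(x_{i})=t^{w}\eta_{i}$ for all $i$.
\item[$(b)$] $v(\varphi(f))>w-c$ for all $f\in\fp$.
\item[$(c)$] For each $f\in T$, either $v(\varphi(f))=v(\psi(f))$, or both values
are greater than $(w-c)/n$.
\end{itemize}
\end{lemma}

\pf Put $S=\Lambda[[x]]$. The ring $\Lambda[\eta_{1},\ldots,\eta_{h}]$ is
$t$-adically complete, so there is a homomorphism of $\Lambda$-algebras
$\sigma:S\rightarrow\Lambda[\eta_{1},\ldots,\eta_{h}]$ with
$\sigma(x_{i})=t^{w}\eta_{i}$. Let
\[
F=X^{r}+s_{1}X^{r-1}+\cdots+s_{r}
\]
be the minimal polynomial of $g$ over the fraction field of $S$. Since $S$ is
normal, $s_{i}\in S$ and $S[g]\simeq S[X]/(F)$. Since $T$ is generated by at most
$C$ elements over $S$, we have $r\leq C$.

Let $s_{i}(0)\in\Lambda$ be the constant term of $s_{i}$. Both $\psi$ and
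$\sigma$ send the $x_{j}$ to elements of value at least $w\geq c$. If
$v(s_{i}(0))\geq c$ for all $i$, then $F(g)=0$ gives $r\,v(\psi(g))\geq c$,
contrary to the choice of $c$. So $v(s_{i}(0))<c$ for some $i$, and then
$v(\sigma(s_{i}))<c$. Therefore the polynomial $\sigma(F)$ has a root
$\theta\in\Omega$ with $v(\theta)<c$. Extend $\sigma$ to $S[g]$ by
$g\mapsto\theta$. As $T$ is integral over $S[g]$ and $\Omega$ is algebraically
closed, this map extends to $\varphi:T\rightarrow\Omega$, and $(a)$ holds.

If $f\in\fp$, then $gf\in\fa$, so $v(\varphi(gf))\geq w$. This gives $(b)$.

For $(c)$, put $u=v(\psi(f))$ and $u'=v(\varphi(f))$. Let
$X^{n}+\lambda_{1}X^{n-1}+\cdots+\lambda_{n}\in\Lambda[X]$ be the characteristic
polynomial of $\psi(f)\in K'$ over $K$. All its roots have value $u$, so
$v(\lambda_{i})\geq iu$ and $v(\lambda_{n})=nu$. The element
$H=f^{n}+\lambda_{1}f^{n-1}+\cdots+\lambda_{n}$ lies in $\fp$. Suppose
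$u\neq u'$. Then exactly one term of $\varphi(H)$ has least value: the first if
$u'<u$, and the last if $u<u'$. Thus $n\min(u,u')=v(\varphi(H))>w-c$ by $(b)$.
\fin

We next choose the direction $\eta$. For $\nu\in\mathbb{N}^{h}$, write
$|\nu|=\nu_{1}+\cdots+\nu_{h}$ and
$\eta^{\nu}=\eta_{1}^{\nu_{1}}\cdots\eta_{h}^{\nu_{h}}$. For an integer $a\geq 1$,
the number of $\nu$ with $|\nu|<a$ is
\[
N=\binom{a+h-1}{h}.
\]
Call $a$ {\em admissible} if $N$ is prime to $q$ and nonzero in $K$.

\begin{lemma}\label{general}
There are infinitely many admissible integers. Let $a$ be one of them and let
$\tau\in\Omega$ satisfy $\tau^{N}=t$. Then there are
$\eta_{1},\ldots,\eta_{h}\in\Lambda_{0}[\tau]$ such that, on writing
\[
\eta^{\nu}=\sum_{r=0}^{N-1}\kappa_{r\nu}\tau^{r}\qquad
(|\nu|<a,\ \kappa_{r\nu}\in\Lambda_{0}),
\]
the $N\times N$ matrix $(\kappa_{r\nu})$ has nonzero determinant
$\delta\in\Lambda_{0}$.
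\end{lemma}

\pf Put $M=q$ if $K$ has characteristic zero, and $M=pq$ if it has characteristic
$p$. If $a=1+h!Mj$ with $j\geq 0$, then
$N=\prod_{i=1}^{h}(1+h!Mj/i)\equiv 1\pmod{M}$, so $a$ is admissible.

The polynomial $X^{N}-t$ is Eisenstein over $\Lambda$, so
$1,\tau,\ldots,\tau^{N-1}$ is a basis of $\Lambda_{0}[\tau]$ over $\Lambda_{0}$.
The determinant is a polynomial, with coefficients in $\Lambda_{0}$, in the
coordinates of $\eta_{1},\ldots,\eta_{h}$ in this basis. As $\Lambda_{0}$ is an
infinite domain, it suffices to show that this polynomial is not zero, and we may
test it on coordinates in $\Omega$.

Since $N\neq 0$ in $K$, we have $\Omega[X]/(X^{N}-t)\simeq\Omega^{N}$. So we need
$N$ points of $\Omega^{h}$ on which no nonzero polynomial of degree less than $a$
vanishes. Take distinct elements $\alpha_{0},\ldots,\alpha_{a-1}$ of $\Omega$ and
the points $\alpha(\nu)=(\alpha_{\nu_{1}},\ldots,\alpha_{\nu_{h}})$ with
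$|\nu|<a$. The polynomial $\prod_{i}\prod_{j<\nu_{i}}(Y_{i}-\alpha_{j})$ has
degree $|\nu|$. It does not vanish at $\alpha(\nu)$, and it vanishes at
$\alpha(\nu')$ unless $\nu'_{i}\geq\nu_{i}$ for all $i$. Hence evaluation at these
points is a surjection from the polynomials of degree less than $a$ onto
$\Omega^{N}$. Both spaces have dimension $N$, so it is bijective. \fin

The following proposition is the form of transversality that we need. It says
that, up to a factor independent of $w$, no form of degree less than $a$ in
$t^{w},x_{1},\ldots,x_{h}$ vanishes on the new curve unless its coefficients lie
in $\fa$.

\begin{proposition}\label{key}
Let $a$ be admissible and let $\eta$ be as in Lemma \ref{general}. There is an
element $b\in T\setminus\fp$ such that, for all sufficiently large $w$, the map
$\varphi$ of Lemma \ref{move} has the following properties:
\begin{itemize}
\item[$(a)$] If $f_{\nu}\in T$ and
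$\sum_{|\nu|<a}\varphi(f_{\nu})\eta^{\nu}=0$, then $bf_{\nu}\in\fa$ for all $\nu$.
\item[$(b)$] $b^{a}\,{\rm ker}\,\varphi\subset\fa^{a}$.
\end{itemize}
\end{proposition}

\pf Put $d=v(\delta)$, $u=c_{0}+d+1$ and $b=gt^{c+u}$. Take $w\geq c+nu$.

Let $L\subset T$ be the $\Lambda$-span of lifts of a $\Lambda$-basis of $O$, so
that $T=L\oplus\fp$. If all the $f_{\nu}$ lie in $\fp$, then $(a)$ is clear.
Otherwise write
\[
f_{\nu}=t^{s}f'_{\nu}+\pi_{\nu},\qquad f'_{\nu}\in L,\quad\pi_{\nu}\in\fp,
\]
where $s\geq 0$ and not all the $f'_{\nu}$ lie in $tL$. By (\ref{conductor}),
$v(\psi(f'_{\nu}))<c_{0}$ for some $\nu$. Put
$\beta_{r}=\sum_{\nu}\kappa_{r\nu}f'_{\nu}$. By Cramer's rule, each
$\delta f'_{\nu}$ is a $\Lambda_{0}$-linear combination of the $\beta_{r}$. Hence
$v(\psi(\beta_{r}))<c_{0}+d$ for some $r$. Consider the sum
\[
\xi=\sum_{|\nu|<a}\varphi(f'_{\nu})\eta^{\nu}
=\sum_{r=0}^{N-1}\varphi(\beta_{r})\tau^{r}.
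\]
Since $(w-c)/n\geq u$, Lemma \ref{move} $(c)$ shows that
$v(\varphi(\beta_{r}))=v(\psi(\beta_{r}))$ whenever one of these two values is
less than $u$. It follows that at least one term $\varphi(\beta_{r})\tau^{r}$ has
value less than $u$. It also follows that, if the $r$-th term has value less than
$u$, then this value lies in $\frac{r}{N}+\frac{1}{q}\mathbb{Z}$. These cosets are
distinct for $0\leq r<N$, because $N$ is prime to $q$. So the least value is
attained by only one term, and $v(\xi)<u$.

On the other hand, $t^{s}\xi=-\sum_{\nu}\varphi(\pi_{\nu})\eta^{\nu}$ has value
greater than $w-c$, by Lemma \ref{move} $(b)$. Thus $s>w-c-u$, and
$f_{\nu}\in\fp+t^{w-c-u}T$. Since $g\fp\subset(y)T$, we get $bf_{\nu}\in\fa$.
This proves $(a)$.

Now let $f\in{\rm ker}\,\varphi$. We show by induction that $b^{j}f\in\fa^{j}$
for $0\leq j\leq a$. The case $j=0$ is trivial. Suppose it holds for some $j<a$,
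and write
\[
b^{j}f=\sum_{|\nu|\leq j}f_{\nu}\,t^{w(j-|\nu|)}x^{\nu},\qquad f_{\nu}\in T.
\]
Applying $\varphi$ and dividing by $t^{wj}$ gives
$\sum_{|\nu|\leq j}\varphi(f_{\nu})\eta^{\nu}=0$. By $(a)$, all the $bf_{\nu}$
lie in $\fa$. Therefore $b^{j+1}f\in\fa^{j+1}$. \fin

\section{Some examples}

In the first two examples, $k$ is a field of characteristic different from $3$.

\begin{example}\label{monomial}{\rm
Let $R=k[[t,y_{1},y_{2}]]$, $\fp=(y_{1},y_{2})$, $x=y$ and $a=2$. Then $N=3$ and we
may take $\eta=(\tau,\tau^{2})$. The kernel of $\varphi$ is the ideal of the
monomial curve $(\tau^{3},\tau^{3w+1},\tau^{3w+2})$. It is generated by
\[
y_{1}^{2}-t^{w}y_{2},\qquad y_{1}y_{2}-t^{2w+1},\qquad y_{2}^{2}-t^{w+1}y_{1}.
\]
Modulo $t^{w}$, these are the three generators of $\fp^{2}$.
}\end{example}

\begin{example}{\rm
The condition that $N$ be prime to $q$ cannot be dropped. Let
$R=k[[s,y_{1},y_{2}]]$, $\fp=(y_{1},y_{2})$ and $t=s^{3}$, so that $q=3$. With the
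same $\eta$ as before, the map $\varphi$ given by $s\mapsto\tau$ and
$y_{i}\mapsto t^{w}\eta_{i}$ has kernel $(y_{1}-s^{3w+1},y_{2}-s^{3w+2})$. This
prime contains the three binomials of Example \ref{monomial}, but it is a
complete intersection.
}\end{example}

\begin{example}\label{sharp}{\rm
Let $(R,\fm)$ be a regular local ring of dimension three. Its primes of height
one are principal, and it has only one prime of height three. So neither
inequality on $h$ in Theorem \ref{imain} can be relaxed. Let $P$ be a prime of
height two and put $m=\mu(P)$. The Hilbert--Burch theorem gives
$P\subset\fm^{m-1}$, so the Hilbert function of $R/P$ takes the value
$\binom{m}{2}$ in degree $m-2$. Since $R/P$ is Cohen--Macaulay of dimension one,
\[
\binom{\mu(P)}{2}\leq e(R/P).
\]
For $h=2$, the primes of Theorem \ref{ilocal} satisfy
$e(R/P)\leq C\binom{\mu(P)}{2}$. So they attain this bound up to a constant.
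}\end{example}

\section{Generators of prime ideals}

\begin{theorem}\label{local}
Let $R$ be a noetherian local domain of dimension $h+1\geq 3$. There is a
constant $C$ such that, for infinitely many integers $a\geq 1$, the ring $R$ has
a prime ideal $P$ of height $h$ with
\[
\mu(P)\geq \binom{a+h-1}{h-1}\qquad\mbox{and}\qquad
e(R/P)\leq C\binom{a+h-1}{h}.
\]
\end{theorem}

\pf We keep the notation of Section \ref{curve}, including the constant $C$. Fix
an admissible $a$. Take $\eta$ and $\delta$ as in Lemma \ref{general}, and $b$ as
in Proposition \ref{key}. None of these depends on $w$. For large $w$, let
$\varphi$ be as in Lemma \ref{move} and put
\[
P=R\cap{\rm ker}\,\varphi .
\]
This is a prime ideal of $R$, and $t\notin P$. We show that it has the required
properties once $w$ is large enough.

We first write down some elements of $P$. By Cramer's rule,
$\delta\Lambda_{0}[\tau]$ is contained in the $\Lambda_{0}$-span of the
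$\eta^{\nu}$ with $|\nu|<a$. So for each $\omega\in\mathbb{N}^{h}$ with
$|\omega|=a$ there is a relation
$\delta\eta^{\omega}=\sum_{|\nu|<a}\lambda_{\omega\nu}\eta^{\nu}$ with
$\lambda_{\omega\nu}\in\Lambda_{0}\subset R$. The element
\[
F_{\omega}=\delta x^{\omega}
-\sum_{|\nu|<a}\lambda_{\omega\nu}\,t^{w(a-|\nu|)}x^{\nu}
\]
belongs to $R$ and is killed by $\varphi$. Thus
\begin{equation}\label{equations}
F_{\omega}\in P\qquad\mbox{and}\qquad
F_{\omega}\equiv\delta x^{\omega}\pmod{t^{w}R}.
\end{equation}

Next we compute the height and bound the multiplicity. The nonzero element
$\delta$ is a polynomial in $t$ over the prime field if $R$ contains a field, and
an integer otherwise. In both cases $\delta$ is $t^{d}$ times a unit of $R$. For
$w>d$ we may divide $F_{\omega}$ by $t^{d}\notin P$, and (\ref{equations}) gives
$(x)^{a}\subset P+tR$. Since $t,x$ is a system of parameters of $R$ and
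$t\notin P$, we have $\dim R/P=1$. Moreover,
\[
e(R/P)\leq\ell(R/(P+tR))\leq\ell(R/((x)^{a}+tR))\leq N\,\ell(R/(t,x))=CN.
\]
Let $Q$ be the preimage of ${\rm ker}\,\varphi$ in $\Rh$. The ring
$\Rh/Q\simeq\varphi(T)$ is an integral extension of $\Lambda$, so it has dimension
one. Hence ${\rm ker}\,\varphi$ has height $h$ in $T$, and ${\rm ht}\,Q\geq h$.
Also $Q$ is minimal over $P\Rh$, because $\dim\Rh/P\Rh=1$. By flatness,
${\rm ht}\,P={\rm ht}\,Q\geq h$. As $P\neq\fm$, we get ${\rm ht}\,P=h$.

It remains to count generators. Put $J=(y)^{a}T$. By the Artin--Rees lemma there
is an integer $c_{1}$, independent of $w$, such that
$J\cap\fn^{w}\subset\fn^{w-c_{1}}J$ for all $w\geq c_{1}$. Let
$p_{1},\ldots,p_{m}$ generate $P$. By Proposition \ref{key} $(b)$,
\[
b^{a}p_{i}\in\fa^{a}\subset J+\fn^{w}.
\]
Choose $z_{i}\in J$ with $b^{a}p_{i}-z_{i}\in\fn^{w}$, and put
$J'=(z_{1},\ldots,z_{m})\subset J$. By (\ref{approx}) and (\ref{equations}),
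$\delta y^{\omega}\in PT+\fn^{w}$ whenever $|\omega|=a$. Hence
$b^{a}\delta J\subset J'+\fn^{w}$. Since both $b^{a}\delta J$ and $J'$ lie in $J$,
\begin{equation}\label{close}
b^{a}\delta J\subset J'+(J\cap\fn^{w})\subset J'+\fn^{w-c_{1}}J.
\end{equation}

By Lemma \ref{param} $(b)$, $\agr{\fp T_{\fp}}$ is a polynomial ring in $h$
variables over $K'$, and $J\otimes_{T}K'$ is its component of degree $a$. This
vector space has dimension $\binom{a+h-1}{h-1}$. Suppose that $m$ is smaller than
this number. Then there is a nonzero $T$-linear map $\rho:J\rightarrow K'$ which
vanishes on $J'$. Its image is a nonzero finitely generated $O$-module, so it has
an element of least value, say $\gamma$. Every element of $\psi(\fn)$ has value at
least $1/q$. Applying $\rho$ to (\ref{close}), we obtain
\[
v(\psi(b^{a}\delta))+\gamma\geq\frac{w-c_{1}}{q}+\gamma .
\]
But $v(\psi(b^{a}\delta))$ is finite and independent of $w$, so this is
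impossible for large $w$. Therefore $\mu(P)\geq\binom{a+h-1}{h-1}$. \fin

\begin{theorem}\label{main}
Let $A$ be a noetherian ring and let $h$ be an integer with $2\leq h<\dim A$.
Then, for every integer $m$, there is a prime ideal $P$ of $A$ of height $h$
with $\mu(P)\geq m$.
\end{theorem}

\pf Choose a prime $\fm$ of $A$ of height $h+1$, and a minimal prime
$\mathfrak{q}\subset\fm$ such that $R=(A/\mathfrak{q})_{\fm}$ has dimension $h+1$.
Since $h\geq 2$, the number $\binom{a+h-1}{h-1}$ tends to infinity with $a$. By
Theorem \ref{local}, $R$ has a prime $P'$ of height $h$ with $\mu(P')\geq m$. Let
$P$ be its preimage in $A$. Then ${\rm ht}\,P\geq h$ and $P\subsetneq\fm$, so
${\rm ht}\,P=h$. Finally $PR=P'$, so $\mu(P)\geq\mu(P')\geq m$. \fin

\section{Uniform bounds}

The following lemma records a consequence of the stratification used in
\cite{pv}.

\begin{lemma}\label{strata}
Let $A$ be a $J$-$2$ ring of finite dimension. Then $\mu(\fm A_{\fm})$ and
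$e(A_{\fm})$ are bounded as $\fm$ runs over the maximal ideals of $A$.
\end{lemma}

\pf Generic flatness and noetherian induction give a finite set of primes with
the following property: each maximal ideal $\fm$ contains a prime $\fp$ of this
set such that $(A/\fp)_{\fm}$ is regular and $\agr{\fp}_{\fm}$ is free over it
(see the proof of Theorem 5.2 in \cite{pv}). Let $I\subset A_{\fm}$ be generated
by lifts of a regular system of parameters of $(A/\fp)_{\fm}$, and let $r$ be the
dimension of this ring. By Proposition 3.4 in \cite{pv}, these lifts form a
regular sequence and $\agr{I}\otimes\agr{\fp A_{\fm}}\simeq\agr{\fm A_{\fm}}$.
So $\agr{\fm A_{\fm}}$ is a polynomial ring in $r$ variables over
$\agr{\fp}\otimes A/\fm$. By freeness, $\agr{\fp}\otimes A/\fm$ has the same
Hilbert function as $\agr{\fp A_{\fp}}$. Since $r\leq\dim A$, only finitely many
Hilbert functions occur among the rings $A_{\fm}$. \fin

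\begin{theorem}\label{global}
Let $A$ be a $J$-$2$ ring, for instance an excellent ring. The following two
conditions are equivalent:
\begin{itemize}
\item[$(i)$] There is an integer $s$ such that $\mu(P)\leq s$ for all prime
ideals $P$ of $A$.
\item[$(ii)$] $\dim A\leq 2$.
\end{itemize}
\end{theorem}

\pf Theorem \ref{main}, with $h=2$, gives $(i)\Rightarrow(ii)$. Assume $(ii)$.
Each prime $P$ contains one of the finitely many minimal primes $\mathfrak{q}$,
and $\mu(P)\leq\mu(\mathfrak{q})+\mu(P/\mathfrak{q})$. So we may suppose that $A$
is a domain. By Forster's theorem \cite{forster},
$\mu(P)\leq\dim A+\sup_{\fm}\mu(PA_{\fm})$, where $\fm$ runs over the maximal
ideals. It is therefore enough to bound $\mu(PA_{\fm})$.

The cases $P=0$ and $P\not\subset\fm$ are trivial, and the case $P=\fm$ follows
from Lemma \ref{strata}. In the remaining case $\dim A_{\fm}=2$ and
$\dim(A/P)_{\fm}=1$. If $A_{\fm}$ is Cohen--Macaulay, then $PA_{\fm}$ is a maximal
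Cohen--Macaulay module of rank one. Hence $\mu(PA_{\fm})\leq e(A_{\fm})$, which is
bounded by Lemma \ref{strata}.

Choose $f\neq 0$ with $A_{f}$ regular. If $A_{\fm}$ is not Cohen--Macaulay, then
$f\in\fm$ and ${\rm depth}\,A_{\fm}=1$, so $\fm$ is an associated prime of $A/fA$.
There are only finitely many such $\fm$. For each of them, the primes of $A_{\fm}$
have a bounded number of generators, by the theorem of Sally recalled in the
introduction. \fin

\begin{corollary}\label{sally}
The prime ideals of a noetherian local ring $R$ have a bounded number of
generators if and only if $\dim R\leq 2$. In particular, if every non-maximal
prime of $R$ is a complete intersection, then $\dim R\leq 2$.
\end{corollary}

\pf If $\dim R\leq 2$, the bound is Sally's \cite{sally}. If $\dim R\geq 3$,
Theorem \ref{main} gives primes of height two with arbitrarily many generators.
These primes are not maximal, and those with more than two generators are not
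complete intersections. \fin

\end{document}
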